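\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Pq}{\mathbb{P}}

\title{Sharp Survival Results for One-Dimensional Contact and Percolation Processes in Random Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Percolation on a stretched lattice and the one-dimensional contact process with random rates are planar models whose disorder is constant along vertical lines. We determine the moment condition under which they have a supercritical phase. The randomly stretched square lattice percolates for some $p<1$ if and only if the stretches have finite mean, which answers a question of Hil\'ario, S\'a, Sanchis and Teixeira. A finite mean also suffices in the oriented model, which answers a question of Jahnel, L\"uchtrath and Vu. For the contact process we prove survival whenever $\E\log[\delta(\lambda+\rho+\delta)/(\lambda\rho)]<0$, a condition from which Liggett deduced in 1992 that the right edge is unbounded. All the sufficient conditions hold in stationary ergodic environments. The proof replaces multiscale analysis by local bounds for an invariant measure, a regeneration inequality and a single contour estimate.
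\end{abstract}

\section{Introduction}

In the contact process of Harris \cite{Harris}, the infected sites of a lattice recover spontaneously and transmit the infection to their neighbours. On $\mathbb Z$ with constant rates, the infection survives once transmission is fast enough. This can be shown by a Peierls argument or by the method of Holley and Liggett \cite{HL}.

The situation changes when the rates are random and frozen in time. A site with a large recovery rate then becomes a vertical barrier in the space-time diagram, and the infection has to cross infinitely many such barriers. The same geometry appears in percolation on a stretched lattice, where all the edges between two consecutive vertical lines share a random length $\ell$ and are open with probability $p^\ell$. The logarithm of the recovery rate plays the role of $\ell$. In both models the basic problem is to decide how heavy the tail of the barriers can be before the supercritical phase disappears.

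Bramson, Durrett and Schonmann \cite{BDS} proved survival for recovery rates taking two values. Liggett \cite{L91} gave conditions for extinction in terms of logarithmic moments. In \cite{L92} he considered independent recovery rates $\delta$ and identically distributed infection rates $\lambda,\rho$ in the two directions, and introduced the variable
\[
w=\frac{\delta(\lambda+\rho+\delta)}{\lambda\rho}.
\]
He proved survival when $\E w<1$. Under the weaker assumption $\E\log w<0$ he showed that the right edge of the process started from a half-line is unbounded, which leaves survival undecided. For constant infection rates, his survival condition requires $\E\delta^2<\infty$. Jahnel, L\"uchtrath and Vu \cite{JLV} recently obtained survival at large infection rates under $\E\delta^{1+\varepsilon}<\infty$.

For the stretched square lattice, Hil\'ario, S\'a, Sanchis and Teixeira \cite{HSST} established a phase transition when $\E\ell^{1+\varepsilon}<\infty$, and asked whether the first moment is the true dividing line. Guedes, Lima, S\'a and Sanchis \cite{GLSS} weakened the hypothesis to $\E[\ell\exp(c\sqrt{\log\ell})]<\infty$ for a large constant $c$. The $(1+\varepsilon)$-moment result was extended to oriented bond-site percolation in \cite{JLV}, where the sufficiency of a first moment is again listed as open. These percolation results rest on multiscale schemes, which use the extra integrability to decouple the environment.

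We answer both questions affirmatively and show that Liggett's logarithmic condition implies survival. As a consequence, provided $\E\log\delta$ is defined, the critical infection rate is finite exactly when $\E\log\delta<+\infty$. Our sufficient conditions are explicit and require no mixing of the environment.

The strategy has a parallel in the work of de Carvalho and de Lima \cite{CL} on the renewal contact process. They observe that a Peierls estimate needs neither independence nor domination by a product measure. It only needs upper bounds on the probability that a prescribed set is entirely closed. Such bounds multiply if the model regenerates at suitable marks, even just in the form of an inequality, and local estimates then control each factor. In \cite{CL} the regeneration runs up the columns. Here it fails in that direction: after averaging over the environment, $k$ edges of a column can all be closed with a probability that is not exponentially small in $k$. Our argument runs along the rows. The closed sets are healthy intervals, and the marks are infected sites. The resulting contours use each column only once, so that a product over columns, and hence a first moment, decides the outcome.

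Two ingredients are borrowed. The regeneration inequality we need was conjectured by Konno \cite{Konno} and proved by van den Berg, H\"aggstr\"om and Kahn \cite{BHK}. The balance equation for healthy intervals is the one behind \cite{HL,L92}, where it is imposed on an auxiliary renewal measure. To our knowledge, the idea that a correlation inequality can stand in for that measure in the homogeneous model is also Konno's. What we add is a bound for the resulting inhomogeneous recursion, valid for arbitrary rates, and a version of the recursion in discrete time.

Section~\ref{sec:main} contains the statements and two examples. The local bounds are derived in Section~\ref{sec:local} and turned into a product estimate in Section~\ref{sec:contour}. Section~\ref{sec:proofs} deduces the theorems, and Appendix~\ref{sec:app} proves the counting lemma used along the way.

\section{Main results}\label{sec:main}

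An \emph{environment} is a stationary ergodic sequence indexed by the spatial coordinate. We write $\E$ for expectation over the environment and $\Pq$ for the law of the model in a fixed environment. The statement $\E Y<0$ includes the assumption $\E Y^+<\infty$ and allows the value $-\infty$. We put $\mathbb N=\{1,2,\dots\}$ and $\mathbb N_0=\mathbb N\cup\{0\}$. Empty products equal $1$.

For the contact process, the environment is a sequence $(\delta_x,\lambda_x,\rho_x)_{x\in\mathbb Z}$ in $(0,\infty)^3$. Site $x$ recovers at rate $\delta_x$, site $x$ infects $x+1$ at rate $\lambda_x$, and site $x+1$ infects $x$ at rate $\rho_x$. Let $\xi_t$ be the infected set at time $t$, with $\xi_0=\{0\}$. By the ergodic theorem, the sums of $1/\lambda_x$ and of $1/\rho_x$ over either half-line diverge almost surely. Hence only finitely many sites are infected in bounded time. Define
\[
w_x:=\frac{\delta_x(\lambda_x+\rho_x+\delta_x)}{\lambda_x\rho_x},
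\qquad
S:=\sum_{n\ge0}\ \prod_{x=0}^{n-1}w_x\in[1,+\infty].
\]

\begin{theorem}\label{thm:cp}
For almost every environment,
\[
\Pq(\xi_t\ne\emptyset\text{ for all }t\ge0)\ge S^{-1}
\qquad\text{and}\qquad
\inf_{t\ge0}\Pq(0\in\xi_t)\ge S^{-2}.
\]
If $\E\log w_0<0$, then $S<\infty$ almost surely, and the process survives.
\end{theorem}

Now let $\lambda_x=\rho_x=\lambda$ for all $x$, and let $\lambda_c$ be the infimum of the values of $\lambda$ for which survival has positive probability. This number is invariant under shifts of the environment, so it is almost surely constant.

\begin{theorem}\label{thm:iff}
Suppose that $m:=\E\log\delta_0$ exists in $[-\infty,+\infty]$. Then $\lambda_c\ge e^m$, and
\[
\lambda_c<+\infty\quad\Longleftrightarrow\quad m<+\infty .
\]
\end{theorem}

The new part is the finiteness of $\lambda_c$. The lower bound goes back to \cite{L91}.

We turn to percolation. The \emph{oriented lattice} has vertices $(x,y)\in\mathbb N_0^2$ with $x+y$ even, and edges from $(x,y)$ to those of $(x\pm1,y+1)$ that lie in $\mathbb N_0^2$. An edge belongs to \emph{column} $x$ if its endpoints have abscissas $x$ and $x+1$. Following \cite{JLV}, take non-increasing functions $\kappa_r:[0,\infty)\to[0,1]$, indexed by a parameter $r$, such that for some $\sigma>0$ and all $n\in\mathbb N$,
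\begin{equation}\label{eq:kappa}
\kappa_r(n)\ge e^{-\sigma n}\ \text{ for all } r,
\qquad
\lim_{r\to\infty}\kappa_r(n)=1 .
\end{equation}
Given an environment $(\alpha_x,\beta_x)_{x\ge0}$ in $[0,\infty)^2$, each vertex with abscissa $x$ is open with probability $\kappa_r(\alpha_x)$ and each edge of column $x$ is open with probability $\kappa_r(\beta_x)$, all independently.

\begin{theorem}\label{thm:oriented}
Assume $\E\alpha_0<\infty$ and $\E\beta_0<\infty$. For all sufficiently large $r$ and almost every environment, the origin starts an infinite oriented path of open vertices and open edges with positive probability.
\end{theorem}

By Kolmogorov's zero-one law, an infinite open path then exists almost surely.

The \emph{stretched square lattice} of \cite{HSST} is unoriented bond percolation on $\mathbb N_0^2$ in an environment $(\ell_x)_{x\ge0}$ of positive lengths. Independently, each vertical edge is open with probability $p$, and each edge $\{(x,y),(x+1,y)\}$ is open with probability $p^{\ell_x}$.

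\begin{theorem}\label{thm:square}
If $\E\ell_0<\infty$, there is $p<1$ such that, for almost every environment, the cluster of the origin is infinite with positive probability. If the $\ell_x$ are i.i.d.\ and $\E\ell_0=\infty$, then for every $p<1$ and almost every environment this cluster is almost surely finite.
\end{theorem}

The second half is an elementary Borel--Cantelli argument of the kind used in \cite{HSST}. The proof of the first half embeds the oriented model in the square lattice, so the moment assumption on $\beta_0$ in Theorem~\ref{thm:oriented} cannot be weakened either.

\begin{example}[Recovery rates without moments]
Let the $\delta_x$ be i.i.d., with $\log\delta_0$ exceeding $u$ with probability $u^{-a}$ for $u\ge1$. Then $\E\delta_0^{\varepsilon}=\infty$ for every $\varepsilon>0$, so the survival criteria of \cite{L92,JLV} do not apply. By Theorem~\ref{thm:iff}, $0<\lambda_c<\infty$ when $a>1$, and $\lambda_c=\infty$ when $0<a\le1$.
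\end{example}

\begin{example}[Barely integrable stretches]
Let the $\ell_x$ be i.i.d., exceeding $u$ with probability $u^{-1}(\log u)^{-a}$ for large $u$. The condition of \cite{GLSS} fails for every $a$. By Theorem~\ref{thm:square}, percolation occurs for some $p<1$ precisely when $a>1$.
\end{example}

\section{Local bounds for the invariant measures}\label{sec:local}

Throughout this section the environment and an integer $N\ge1$ are fixed. We consider configurations $\eta\in\{0,1\}^{\{0,\dots,N\}}$ in which site $N$ is permanently infected, that is, $\eta(N)=1$. For $-1\le k<l\le N$ let
\[
V(k,l):=\{\eta(x)=0\text{ for all }k<x<l\}.
\]
To a law $\pi$ on configurations we associate
\[
p_j=\pi\bigl(\eta(j)=1\bigr),\qquad
G(k,l)=\pi\bigl(\eta(k)=1,\,V(k,l)\bigr),\qquad
H(k,l)=\pi\bigl(V(k,l),\,\eta(l)=1\bigr),
\]
with the convention $G(-1,l)=0$. For $k<j<l$, let
\[
O(k,j,l):=V(k,j)\cap\{\eta(j)=1\}\cap V(j,l)
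\]
be the event that $j$ is the only infected site strictly between $k$ and $l$.

An \emph{elementary operation} is one of the following two random maps, each acting with a prescribed probability and otherwise doing nothing. A \emph{recovery} at $x<N$ sets $\eta(x)=0$. A \emph{transmission} from $x$ to a neighbour $x'$ replaces $\eta(x')$ by $\eta(x)\vee\eta(x')$.

\begin{lemma}[Regeneration at an infected site]\label{lem:regen}
Suppose that $\pi$ is obtained from the fully infected configuration by finitely many independent elementary operations, or is a limit of such laws. Then, for $-1\le k<j<l\le N$,
\begin{equation}\label{eq:regen}
p_j\,\pi\bigl(O(k,j,l)\bigr)\le H(k,j)\,G(j,l).
\end{equation}
\end{lemma}

\begin{proof}
We use the following case of \cite[Theorem 4]{BHK}. Consider independent bond percolation, with arbitrary edge probabilities, on a finite planar graph whose edges may be oriented. Suppose that a face is bounded by a cycle (ignoring orientations) consisting, in cyclic order, of an arc $U$, an arc $A$, a vertex $z$ and an arc $B$. Then, conditionally on $\{U\to z\}$, the indicators of the events $\{U\to a\}$, $a\in A$, and $\{U\not\to b\}$, $b\in B$, are positively associated.

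Given $M\ge1$ operations, take the grid $\{0,\dots,N\}\times\{0,\dots,M\}$ with vertical edges oriented upwards. If the $i$th operation is a recovery at $x$ acting with probability $q$, the edge $(x,i-1)\to(x,i)$ is closed with probability $q$. If it is a transmission from $x$ to $x'$ acting with probability $q$, the horizontal edge $(x,i)\to(x',i)$ is open with probability $q$. All other vertical edges are open, and all other horizontal edges are closed. Let $U$ be the bottom row. Site $x$ ends up infected if and only if $U\to(x,M)$.

Apply the quoted result to the outer face, with $z=(j,M)$ and $A$ the arc on the left. The indicator of $V(k,j)$ is a decreasing function of the associated family, and that of $V(j,l)$ is an increasing function of it. The two events are therefore negatively correlated given $\eta(j)=1$, which is \eqref{eq:regen}. The inequality is trivial if $p_j=0$, and it passes to limits.
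\end{proof}

We first apply this in continuous time. Run the contact process on $\{0,\dots,N\}$ from the fully infected configuration, with recoveries at $N$ suppressed. Its law converges to an invariant law $\pi$.

\begin{lemma}[Local bounds for the contact process]\label{lem:cont}
For this law all $p_j$ are positive, and $p_{j+1}/p_j\le1+\delta_j/\rho_j$ for $0\le j<N$. Moreover, for $k\ge-1$ and $k+2\le l\le N$,
\begin{equation}\label{eq:rec}
\lambda_kG(k,l)+\rho_{l-1}H(k,l)\le\sum_{k<j<l}\frac{\delta_j}{p_j}\,H(k,j)\,G(j,l).
\end{equation}
\end{lemma}

\begin{proof}
The process leaves $V(k,l)$ when $k$ infects $k+1$ or $l$ infects $l-1$. It enters $V(k,l)$ when the only infected site of the interval recovers. By invariance,
\begin{equation}\label{eq:balance}
\lambda_kG(k,l)+\rho_{l-1}H(k,l)=\sum_{k<j<l}\delta_j\,\pi\bigl(O(k,j,l)\bigr).
\end{equation}
Taking $(k,l)=(j-1,j+1)$ gives
\[
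\delta_jp_j\ge\rho_j\,\pi\bigl(\eta(j)=0,\ \eta(j+1)=1\bigr)\ge\rho_j(p_{j+1}-p_j).
\]
Since $p_N=1$, this proves the first two assertions.

The generator is a finite sum $\sum_iQ_i$, with one term for each recovery and each transmission. For large $n$, the matrix $I+tQ_i/n$ describes an elementary operation, and $\bigl(\prod_i(I+tQ_i/n)\bigr)^n$ converges to the transition matrix at time $t$. Hence Lemma~\ref{lem:regen} applies to $\pi$. Inserting \eqref{eq:regen} into \eqref{eq:balance} yields \eqref{eq:rec}.
\end{proof}

The oriented lattice calls for a discrete counterpart. Let $b_0,\dots,b_N\in(0,1]$, and define three stages.
\begin{itemize}
\item Stage $\mathsf C$ attempts a recovery at each $x<N$ in turn, with probability $1-b_x$.
\item Stage $\mathsf P_i$, for $i\in\{0,1\}$, treats each pair $\{x-1,x\}$ with $1\le x\le N$ and $x\equiv i\pmod 2$. It performs both transmissions within the pair, with probability one.
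\end{itemize}
A \emph{cycle} is the sequence $\mathsf P_0,\mathsf C,\mathsf P_1,\mathsf C$. Let $L$ be its number of elementary operations. Each cycle contains two recovery attempts at every $x<N$, and one transmission in each direction between any two neighbours.

Start from the fully infected configuration and repeat the cycle. By monotonicity, the law after $nL+s$ operations converges as $n\to\infty$ to a law $\pi_s$, and $\pi_{s+L}=\pi_s$. For this chain we let $p_j$, $G(k,l)$ and $H(k,l)$ denote the \emph{maxima over $s$} of the corresponding quantities for $\pi_s$.

\begin{lemma}[Local bounds for the periodic chain]\label{lem:disc}
All $p_j$ are positive. For $0\le j<N$ and every $s$,
\begin{equation}\label{eq:phases}
\pi_s\bigl(\eta(j)=1\bigr)\ge b_j^2\,p_j,
\qquad
p_{j+1}/p_j\le b_{j+1}^{-2}.
\end{equation}
Moreover, \eqref{eq:rec} holds with
\[
\lambda_j=b_j^2,\qquad \rho_j=b_{j+1}^2,\qquad \delta_j=4(1-b_j)/b_j^2 .
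\]
\end{lemma}

\begin{proof}
Start the chain from $\pi_0$, so that its law is periodic. Whatever the current phase, an infected site $x$ escapes recovery during the next $L$ operations with probability at least $b_x^2$. In that case it is infected at every phase, and it transmits to each of its neighbours along the way. Starting from a phase at which $p_j$, respectively $p_{j+1}$, is attained gives the two inequalities in \eqref{eq:phases}. Positivity follows from $p_N=1$.

Fix $k,l$ with $l\ge k+2$. Let $\Phi$ be the expected number of exits from $V(k,l)$ during $L$ consecutive operations. By periodicity, $\Phi$ does not depend on the starting phase and equals the expected number of entrances.

Suppose that $V(k,l)$ holds and $k$ is infected. If $k$ escapes recovery during the next $L$ operations, then it infects $k+1$, so an exit occurs. Thus $\Phi\ge b_k^2G(k,l)$ for $k\ge0$. In the same way, $\Phi\ge b_l^2H(k,l)$.

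An entrance requires a recovery at some $j$ from a configuration in $O(k,j,l)$. Applying Lemma~\ref{lem:regen} to each $\pi_s$, and then \eqref{eq:phases}, we obtain
\[
\Phi\le\sum_{k<j<l}2(1-b_j)\max_s\pi_s\bigl(O(k,j,l)\bigr)
\le\sum_{k<j<l}\frac{2(1-b_j)}{b_j^2\,p_j}\,H(k,j)\,G(j,l).
\]
The left side of \eqref{eq:rec} is at most $2\Phi$, and the claim follows.
\end{proof}

\section{Regenerative contour estimate}\label{sec:contour}

From now on only two properties of the arrays $G$ and $H$ matter. Let $p_0,\dots,p_N>0$, and let $\delta_j\ge0$ and $\lambda_j,\rho_j>0$ for $0\le j<N$. Consider nonnegative numbers $G(k,l)$ and $H(k,l)$, $-1\le k<l\le N$, such that
\begin{itemize}
\item[(I)] $G(-1,l)=0$, $\ G(k,k+1)=p_k$ for $k\ge0$, and $H(k,k+1)=p_{k+1}$ for $k\ge-1$;
\item[(II)] inequality \eqref{eq:rec} holds whenever $l\ge k+2$.
\end{itemize}
Both families of Section~\ref{sec:local} have these properties.

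Iterating (II) splits a healthy interval at its last infected site, then splits the two pieces, and so on. A complete splitting plays the part of a Peierls contour, and it charges every site exactly once. There are exponentially many splittings, but the two terms on the left of \eqref{eq:rec} share a single upper bound, and this compensates for their number.

\begin{proposition}\label{prop:contour}
Under {\rm(I)} and {\rm(II)}, for $0\le l\le N$,
\[
H(-1,l)\le p_0\prod_{j=0}^{l-1}\delta_j\Bigl(\frac1{\rho_j}+\frac{p_{j+1}}{p_j\,\lambda_j}\Bigr).
\]
\end{proposition}

\begin{proof}
Set $\lambda_{-1}=\rho_{-1}=1$. For all $-1\le k<l\le N$ define
\[
F(k,l):=\lambda_kG(k,l)+\rho_{l-1}H(k,l),
\]
and choose $\theta(k,l)\in[0,1]$ such that
\[
\rho_{l-1}H(k,l)=\theta(k,l)F(k,l),\qquad
\lambda_kG(k,l)=\bigl(1-\theta(k,l)\bigr)F(k,l).
\]
With $c_j:=\delta_j/(p_j\rho_{j-1}\lambda_j)$, property (II) reads
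\[
F(k,l)\le\sum_{k<j<l}c_j\,\theta(k,j)\bigl(1-\theta(j,l)\bigr)F(k,j)F(j,l).
\]
Define $T$ by $T(k,k+1)=1$ and, for $l\ge k+2$,
\begin{equation}\label{eq:T}
T(k,l)=\sum_{k<j<l}\theta(k,j)\bigl(1-\theta(j,l)\bigr)T(k,j)T(j,l).
\end{equation}
Induction on $l-k$ gives
\begin{equation}\label{eq:F}
F(k,l)\le T(k,l)\prod_{k<j<l}c_j\ \prod_{i=k}^{l-1}F(i,i+1).
\end{equation}
By Lemma~\ref{lem:count} in the Appendix, $T(k,l)\le1$.

Take $k=-1$. By (I) we have $F(-1,l)=\rho_{l-1}H(-1,l)$, $F(-1,0)=p_0$, and $F(j,j+1)=\lambda_jp_j+\rho_jp_{j+1}$ for $j\ge0$. Also,
\[
\prod_{j=0}^{l-1}c_j=\rho_{l-1}\prod_{j=0}^{l-1}\frac{\delta_j}{p_j\lambda_j\rho_j}.
\]
Substituting in \eqref{eq:F} and cancelling $\rho_{l-1}$, we find
\[
H(-1,l)\le p_0\prod_{j=0}^{l-1}\frac{\delta_j(\lambda_jp_j+\rho_jp_{j+1})}{p_j\lambda_j\rho_j},
\]
which is the stated bound.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

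\begin{proof}[Proof of Theorem~\ref{thm:cp}]
Fix $N$ and let $\pi$ be the law of Lemma~\ref{lem:cont}. That lemma and Proposition~\ref{prop:contour} give
\[
H(-1,l)\le p_0\prod_{j=0}^{l-1}\delta_j\Bigl(\frac1{\rho_j}+\frac1{\lambda_j}+\frac{\delta_j}{\lambda_j\rho_j}\Bigr)=p_0\prod_{j=0}^{l-1}w_j .
\]
Now $H(-1,l)$ is the probability that the leftmost infected site is $l$, and these probabilities add up to one because $N$ is infected. Therefore $p_0\ge1/S$.

The weights $w_x$ do not change when $\lambda_x$ and $\rho_x$ are exchanged, so the same bound holds for the auxiliary process with exchanged rates. Reverse time in its graphical construction. The probability that it has site $0$ infected at time $t$ equals the probability that the original process, started from $\{0\}$ and restricted to $\{0,\dots,N\}$, either infects $N$ by time $t$ or is still alive at time $t$. An infection confined to $\{0,\dots,N-1\}$ dies out almost surely. Letting $t\to\infty$, we see that the restricted process reaches $N$ with probability at least $1/S$.

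These events decrease with $N$. So, with probability at least $1/S$, the process restricted to $\mathbb N_0$ infects infinitely many sites. This cannot happen in bounded time, and hence it survives. The first inequality follows.

For the second, consider infection paths within $\mathbb N_0$. Let $A$ be the event that one joins $(0,0)$ to $\mathbb N_0\times\{t\}$, and $B$ the event that one joins $\mathbb N_0\times\{0\}$ to $(0,t)$. We have shown that $\Pq(A)\ge1/S$. Time reversal and the symmetry of $w_x$ give $\Pq(B)\ge1/S$. Both events are increasing in the arrows and decreasing in the recovery marks, so $\Pq(A\cap B)\ge S^{-2}$ by the Harris--FKG inequality. On $A\cap B$ the two paths meet, and thus $0\in\xi_t$.

Finally, if $\E\log w_0<0$, the ergodic theorem shows that the terms of $S$ decay at least exponentially fast, almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
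If $m<+\infty$, then $\E\log^+\delta_0<\infty$, and
\[
\E\log w_0=m-\log\lambda+\E\log(2+\delta_0/\lambda)
\]
is negative for large $\lambda$. Theorem~\ref{thm:cp} gives $\lambda_c<+\infty$.

Now let $\lambda<e^m$. In the graphical construction, start a marker $R_t$ at $0$. Move it one step to the right along each rightward arrow leaving its position, and one step to the left at each recovery mark at its position. These rules preserve the inclusion $\xi_t\subseteq(-\infty,R_t]$.

The marker is a birth-and-death chain with rate $\lambda$ to the right and rate $\delta_x$ to the left, non-explosive by stationarity. The increments $a_x=\varphi(x+1)-\varphi(x)$ of its scale function satisfy $a_x=a_{x-1}\delta_x/\lambda$. By the ergodic theorem they diverge as $x\to+\infty$ and decay at least exponentially as $x\to-\infty$. Hence $\varphi(+\infty)=+\infty$ and $\varphi(-\infty)$ is finite, so $R_t\to-\infty$.

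The mirror construction gives $R'_t\to+\infty$ with $\xi_t\subseteq[R'_t,+\infty)$. Thus $\xi_t$ is eventually empty. This proves $\lambda_c\ge e^m$, and in particular $\lambda_c=+\infty$ when $m=+\infty$.
\end{proof}

The two percolation theorems follow from an explicit criterion for bond percolation.

\begin{proposition}\label{prop:bond}
Let $(b_x)_{x\ge0}$ be an environment in $(0,1]$. On the oriented lattice, let the edges of column $x$ be open with probability $b_x$, independently. If $\E\log(1/b_0)<\infty$ and
\begin{equation}\label{eq:crit}
\log8+\E\log(1-b_0)+6\,\E\log(1/b_0)<0,
\end{equation}
then, for almost every environment, the origin starts an infinite open path with positive probability.
\end{proposition}

\begin{proof}
Put $v_x:=8(1-b_x)/(b_x^4b_{x+1}^2)$. The left side of \eqref{eq:crit} is $\E\log v_0$, so
\[
S':=\sum_{n\ge0}\ \prod_{x=0}^{n-1}v_x<\infty\quad\text{almost surely}.
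\]
Fix $N$ and consider the periodic chain of Lemma~\ref{lem:disc}. For its parameters,
\[
\delta_j\Bigl(\frac1{\rho_j}+\frac{p_{j+1}}{p_j\lambda_j}\Bigr)
\le\frac{4(1-b_j)}{b_j^2}\Bigl(\frac1{b_{j+1}^2}+\frac1{b_j^2b_{j+1}^2}\Bigr)\le v_j .
\]
Decomposing $\pi_0$ according to the leftmost infected site and using Proposition~\ref{prop:contour}, we get $1\le\sum_{l=0}^NH(-1,l)\le p_0S'$. By \eqref{eq:phases},
\begin{equation}\label{eq:pi0}
\pi_0\bigl(\eta(0)=1\bigr)\ge b_0^2/S'.
\end{equation}

It remains to relate the chain to the lattice. Column $i$ contains exactly one edge between heights $y$ and $y+1$, which we call $e(i,y)$. For $x,y\ge1$, the vertex $(x,y)$ has incoming edges $e(x-1,y-1)$, $e(x,y-1)$ and outgoing edges $e(x-1,y)$, $e(x,y)$. For $x=0$ only the edges of column $0$ are present. An oriented path from the origin is therefore a sequence of edges $e(i_0,0),e(i_1,1),\dots$ with $i_0=0$, in which either $i_y=i_{y-1}$, or $\{i_{y-1},i_y\}=\{x-1,x\}$ for some $x\equiv y\pmod2$.

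Run $n$ cycles from the fully infected configuration and read the stages backwards. They are $\mathsf C,\mathsf P_1,\mathsf C,\mathsf P_0,\dots$. Number the stages $\mathsf C$ in this order by $y=0,\dots,2n-1$. For $i<N$, declare $e(i,y)$ closed when the recovery attempt at $i$ in stage $y$ succeeds. This gives these edges their correct joint law.

If site $0$ is infected at the end, tracing its infection backwards produces an open path from the origin. The tracing stops either on reaching site $N$ or after all $2n$ stages $\mathsf C$, so the path has at least $\min\{N,2n\}$ edges. Letting $n\to\infty$ and using \eqref{eq:pi0}, an open path with $N$ edges starts at the origin with probability at least $b_0^2/S'$. Let $N\to\infty$ and apply K\"onig's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oriented}]
We first absorb the vertices into the edges. Let
\[
q_x:=1-\sqrt{1-\kappa_r(\alpha_x)}\ \ge\ \kappa_r(\alpha_x)/2 .
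\]
Give each vertex with abscissa $x$ two independent coins with success probability $q_x$, one for each outgoing edge (the second is a spare when $x=0$). Declare the vertex open if at least one coin succeeds. This has probability $\kappa_r(\alpha_x)$, as required.

Call an edge \emph{good} if it is open and its coin succeeds. An infinite path of good edges has all its vertices and edges open. Edges are good independently, those of column $x$ with probability at least
\[
b_x:=\kappa_r(\beta_x)\,q_x\,q_{x+1}.
\]
By \eqref{eq:kappa} and monotonicity, $\kappa_r(u)\ge e^{-\sigma(u+1)}$ and $\kappa_r(u)\to1$ for every real $u\ge0$. Hence $b_0\to1$ almost surely as $r\to\infty$, and
\[
0\le\log(1/b_0)\le\log4+\sigma(3+\beta_0+\alpha_0+\alpha_1).
\]
The right side is integrable, so $\E\log(1/b_0)\to0$ by dominated convergence. By Jensen's inequality, $\E\log(1-b_0)\le\log\E(1-b_0)\to-\infty$. Thus \eqref{eq:crit} holds for all large $r$, and Proposition~\ref{prop:bond} applies.
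\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
Assume $\E\ell_0<\infty$. Declare the oriented edge $(x,y)\to(x\pm1,y+1)$ open if the horizontal edge $\{(x,y),(x\pm1,y)\}$ is open. Declare a vertex $(x,y)$ of the oriented lattice, with $y\ge1$, open if the vertical edge $\{(x,y-1),(x,y)\}$ is open. Vertices at height $0$ are opened independently with probability $p$.

A horizontal edge has exactly one endpoint with even coordinate sum, so no edge of the square lattice is used twice. We obtain the model of Theorem~\ref{thm:oriented} with $\alpha_x=1$, $\beta_x=\ell_x$ and $\kappa_r(u)=p^u$. Here we take $p=1-1/r$ with $r\ge2$, so that \eqref{eq:kappa} holds with $\sigma=\log2$. Each step of an open oriented path corresponds to an open horizontal edge followed by an open vertical edge. The first assertion follows.

Now let the $\ell_x$ be i.i.d.\ with infinite mean. By the Borel--Cantelli lemma, $\limsup_n\ell_n/n=\infty$ almost surely. Fix $p\in(0,1)$ and put $h_n=\lceil n(1-p)^{-(n+1)}\rceil$. An infinite cluster at the origin must leave the box $\{0,\dots,n\}\times\{0,\dots,h_n-1\}$. Leaving through the top requires an open edge in each of $h_n$ disjoint rows of $n+1$ vertical edges. Leaving through the right side requires one of $h_n$ edges of length $\ell_n$ to be open. The probability of an infinite cluster at the origin is therefore at most
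\[
\bigl(1-(1-p)^{n+1}\bigr)^{h_n}+h_np^{\ell_n}\le e^{-n}+h_np^{\ell_n}.
\]
Since $\log h_n=O(n)$, the right side tends to zero along a subsequence.
\end{proof}

\appendix

\section{Contour counting estimates}\label{sec:app}

Here we prove the bound on $T$ used in Proposition~\ref{prop:contour}.

Let $A$ be a finite set of at least two integers. A \emph{splitting} of $A$ is a binary tree whose nodes are pairs of points of $A$, built as follows. The root is $(\min A,\max A)$. A node $(k,l)$ with no point of $A$ strictly between $k$ and $l$ is a leaf. Any other node $(k,l)$ is split at some $j\in A$ with $k<j<l$, and has left child $(k,j)$ and right child $(j,l)$. In any splitting, each pair occurs at most once, the leaves are the pairs of consecutive points of $A$, and each interior point of $A$ splits exactly one node.

\begin{lemma}\label{lem:count}
For any choice of the numbers $\theta(\cdot,\cdot)\in[0,1]$, the solution of \eqref{eq:T} with $T(k,k+1)=1$ satisfies $T(k,l)\le1$.
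\end{lemma}

\begin{proof}
Label each pair $(i,j)$, independently, \emph{left} with probability $\theta(i,j)$ and \emph{right} otherwise. Call a splitting \emph{compatible} if all its left children are labelled left and all its right children are labelled right. Expanding \eqref{eq:T} shows that $T(k,l)$ is the expected number of compatible splittings of $\{k,\dots,l\}$. It is thus enough to prove that, for any labelling, a set $A$ has at most one compatible splitting.

We use induction on $|A|$, the case $|A|=2$ being trivial. Let $|A|\ge3$ and take two compatible splittings. The first has a node $(i,i')$ whose children $(i,j)$ and $(j,i')$ are both leaves. These two pairs are labelled left and right respectively, and they are also leaves of the second splitting. By compatibility, $(i,j)$ is a left child there and $(j,i')$ is a right child. Each of them therefore has a parent that is split at $j$. Only one node is split at $j$, so that node is $(i,i')$ in the second splitting as well.

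Deleting these two leaves from both trees gives two compatible splittings of $A\setminus\{j\}$. They coincide by the induction hypothesis, and hence so do the original ones.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHK} J. van den Berg, O. H\"aggstr\"om and J. Kahn. Proof of a conjecture of N. Konno for the 1D contact process. In \emph{Dynamics \& Stochastics}, IMS Lecture Notes Monogr. Ser. 48 (2006), 16--23. arXiv:math/0608216.

\bibitem{BDS} M. Bramson, R. Durrett and R. H. Schonmann. The contact process in a random environment. \emph{Ann. Probab.} 19 (1991), 960--983.

\bibitem{CL} G. O. de Carvalho and L. R. de Lima. Improved survival results for the one-dimensional renewal contact process. arXiv:2605.30121 (2026).

\bibitem{GLSS} I. Guedes, P. C. Lima, M. S\'a and R. Sanchis. Phase transition on randomly horizontally stretched square lattice. arXiv:2508.11763 (2025).

\bibitem{Harris} T. E. Harris. Contact interactions on a lattice. \emph{Ann. Probab.} 2 (1974), 969--988.

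\bibitem{HSST} M. R. Hil\'ario, M. S\'a, R. Sanchis and A. Teixeira. Phase transition for percolation on a randomly stretched square lattice. \emph{Ann. Appl. Probab.} 33 (2023). arXiv:1912.03320.

\bibitem{HL} R. Holley and T. M. Liggett. The survival of contact processes. \emph{Ann. Probab.} 6 (1978), 198--206.

\bibitem{JLV} B. Jahnel, L. L\"uchtrath and A. D. Vu. Oriented bond-site percolation in random environment and contact processes with periodic recovery. arXiv:2507.00329 (2025).

\bibitem{Konno} N. Konno. \emph{Phase Transitions of Interacting Particle Systems}. World Scientific, 1994.

\bibitem{L91} T. M. Liggett. Spatially inhomogeneous contact processes. In \emph{Spatial Stochastic Processes}, Progr. Probab. 19, Birkh\"auser (1991), 105--140.

\bibitem{L92} T. M. Liggett. The survival of one-dimensional contact processes in random environments. \emph{Ann. Probab.} 20 (1992), 696--723.

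\end{thebibliography}

\end{document}
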